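\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\G}{\Gamma}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\FV}{\mathrm{FV}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\NP}{\mathrm{NP}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Higman embeddings with polynomial Dehn functions]{Higman embeddings with polynomial higher-dimensional Dehn functions}
\author{Claude}
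\date{Autonomous unpublished manuscript}

\begin{abstract}
We embed every finitely generated recursively presented group in a group of type $\F_\infty$ whose $k$-dimensional Dehn functions are polynomially bounded for all $k\geq 2$. We also show, for each $n$, that a finitely generated group has word problem in $\NP$ if and only if it embeds in a group of type $\F_{n+1}$ with polynomially bounded Dehn functions in dimensions $1,\dots,n$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Ever since Dehn's work on surface groups, the word problem has been studied by counting the relators needed to fill a loop. Gromov~\cite{gromov} treated this count as a geometric invariant and proposed an analogue in every dimension. Suppose that $\G$ is of type $\F_{k+1}$, so that it has a classifying space with finite $(k+1)$-skeleton. The $k$-dimensional Dehn function $\delta^{(k)}_\G(x)$ is the largest volume needed to fill a $k$-sphere of volume at most $x$ in the universal cover. Filling cycles by chains gives the homological version $\FV^{k+1}_\G(x)$.

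In dimension one the connection with computation is well understood. Higman~\cite{higman} proved that the finitely generated subgroups of finitely presented groups are the recursively presented ones. Birget, Ol$'$shanskii, Rips and Sapir~\cite{bors} made this quantitative: a finitely generated group has word problem in $\NP$ exactly when it embeds in a finitely presented group with polynomially bounded $\delta^{(1)}$.

In higher dimensions, Papasoglu~\cite{papa} showed that $\delta^{(2)}$ always has a recursive upper bound, and Young~\cite{young} used groups with unsolvable word problem to show that $\delta^{(k)}$ need not have one for $k\geq3$. Dense sets of exponents were realized in~\cite{bbfs,bf}, and Barnard, Brady and Dani~\cite{bbd} realized towers of exponentials in dimension two. In~\cite[Remark~1.2]{bbd} they describe a suggestion of Pride for obtaining large $2$-dimensional Dehn functions. It calls for embeddings into groups of type $\F_3$ with polynomial $\delta^{(1)}$, and they explain why the groups of~\cite{bors} are unlikely to be of type $\F_3$.

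Even without bounds, the existence of such embeddings remained open until recently; see~\cite{fz}. Sapir~\cite{sapir} had treated aspherical presentations, and Leary~\cite{leary2} had embedded every countable group in a group of type $\FP_2$. Bartholdi and Mikhailov~\cite{bm} have now embedded every finitely presented group in a group of type $\F_n$ for any given $n$, and a preprint of OpenAI~\cite{openai} does so with $n=\infty$. These statements give no bounds on fillings in the ambient group.

Our aim is to prove embedding theorems that control the Dehn functions in every dimension. Call a nondecreasing function $t\colon\N\to\N$ with $t(x)\geq x$ a \emph{time bound} for a finitely generated group $G$ if some nondeterministic Turing machine accepts exactly the words that are trivial in $G$, and accepts those of length at most $x$ within $t(x)$ steps. A time bound exists if and only if $G$ is recursively presented.

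\begin{theorem}\label{thm:infty}
Let $G$ be a finitely generated group with time bound $t$, and let $\omega\colon\N\to\N$ be any computable, nondecreasing, unbounded function. Then $G$ embeds in a group $H$ of type $\F_\infty$ such that
\begin{enumerate}
\item $\delta^{(k)}_H$ for $k\geq2$, and $\FV_H^{k+1}$ for $k\geq 1$, are all polynomially bounded;
\item $\delta^{(1)}_H(x)\leq t(x^{\omega(x)})^C$ for some constant $C$ and all large $x$.
\end{enumerate}
\end{theorem}

Taking $G$ to be Higman's universal group, we get a single group of type $\F_\infty$ that contains every finitely presented group and satisfies a polynomial isoperimetric inequality in each dimension $k\geq2$. So these inequalities, even taken all together, put no restriction on subgroups. By (2), if $G$ has solvable word problem then so does $H$. When only finitely many dimensions are required, $\omega$ can be replaced by a constant.

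\begin{theorem}\label{thm:np}
Let $G$ be a finitely generated group with time bound $t$, and let $n\geq1$. Then $G$ is an undistorted subgroup of a group $H$ of type $\F_{n+1}$ such that $\delta^{(k)}_H$ for $2\leq k\leq n$, and $\FV_H^{k+1}$ for $1\leq k\leq n$, are polynomially bounded, and $\delta^{(1)}_H(x)\leq t(x^C)^C$ for some $C$ and all large $x$.

In particular, the word problem of $G$ is in $\NP$ if and only if $G$ embeds in a group of type $\F_{n+1}$ for which $\delta^{(1)},\dots,\delta^{(n)}$ are all polynomially bounded.
\end{theorem}

This allows Pride's suggestion to be carried out, and then iterated. The outcome is that Dehn functions in different dimensions are independent of one another.

\begin{theorem}\label{thm:indep}
Let $I\subseteq\{1,\dots,n\}$ and let $f$ be a computable function. There is a group of type $\F_{n+1}$, with word problem in $\NP$, for which $\delta^{(k)}\succeq f$ when $k\in I$, and $\delta^{(k)}$ is polynomially bounded for all other $k\leq n$.
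\end{theorem}

\begin{remark}\label{rem:omega}
When the word problem of $G$ is in $\NP$, Theorem~\ref{thm:infty} bounds $\delta^{(1)}_H$ by $x^{C\omega(x)}$, where $\omega$ may grow as slowly as any unbounded computable function. We do not know whether a polynomial bound is always possible in a group of type $\F_\infty$. Theorem~\ref{thm:fp} reduces this to a question in which finite presentability plays no part.
\end{remark}

The plan of the paper is the following. Section~\ref{sec:prelim} sets up a way of measuring fillings in groups that are only finitely generated. Section~\ref{sec:overview} explains the ideas and their origins, and Section~\ref{sec:groups} defines the groups, which are listed in Table~\ref{table}. In Section~\ref{sec:lower} we deduce Theorem~\ref{thm:indep} from Theorem~\ref{thm:np}. Theorem~\ref{thm:np} is proved in Section~\ref{sec:upper} and Theorem~\ref{thm:infty} in Section~\ref{sec:fp}. Both rest on a small cancellation lemma for trees, whose proof is postponed to Section~\ref{sec:sc}. We use the main theorem of~\cite{bors}, but not the results of~\cite{bm,openai}.

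\section{Preliminaries}\label{sec:prelim}

We write $\N$ for the positive integers, and $f\preceq g$ if $f(x)\leq Cg(Cx)+Cx$ for some $C$. Let $X$ be the universal cover of a $K(\G,1)$ with finite $(k+1)$-skeleton. Volumes of spheres and balls in $X$ are measured by counting cells, using the admissible maps of~\cite{bbfs}. The number $\FV^{k+1}_\G(x)$ is the least $y$ such that every integral cellular $k$-cycle of $\ell^1$-norm at most $x$ bounds a chain of norm at most $y$. For $k\geq2$ the Hurewicz theorem gives
\begin{equation}\label{eq:hurewicz}
\delta^{(k)}_\G\preceq\FV^{k+1}_\G ;
\end{equation}
see~\cite{abdy}. The corresponding inequality fails for $k=1$.

A \emph{derivation} of a word $w$ from a set of words $\cR$ is an expression of $w$, in the free group, as a product of conjugates of members of $\cR^{\pm1}$. Its \emph{length} is the total number of letters in the expression. A finitely generated subgroup is \emph{polynomially distorted} if its distortion function is bounded by a polynomial.

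\begin{theorem}[{\cite[Theorem 1.1]{bors}}]\label{thm:bors}
A finitely generated group with time bound $t$ is an undistorted subgroup of a finitely presented group $B$ with $\delta^{(1)}_B(x)\leq t(x^C)^C$ for some $C$ and all large $x$.
\end{theorem}

The bound stated in~\cite{bors} is $x^2T(x^2)^4$, for a time bound $T$ with $T^4$ superadditive. We apply it with $T(x)=xt(x)$.

\subsection{Polynomial fillings}
Let $\G$ be a finitely generated group. A \emph{$k$-simplex} in $\G$ is a $(k+1)$-tuple of elements, and $C_*(\G)$ is the resulting integral chain complex. The \emph{scale} of a chain is the largest diameter of its simplices. Its \emph{size} is its $\ell^1$-norm plus the largest word length of a vertex.

\begin{definition}
For $k\geq1$, the group $\G$ has \emph{property $\cQ_k$} if for every $r$ there are a number $r'$ and a polynomial $p$ such that every $k$-cycle of scale at most $r$ and size at most $x$ bounds a chain of scale at most $r'$ and size at most $p(x)$. For $1\leq n\leq\infty$, it is of \emph{type $\cP_n$} if it has $\cQ_k$ for $1\leq k<n$.
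\end{definition}

Every finitely generated group is of type $\cP_1$, and its reduced $0$-cycles have fillings of this kind.

\begin{lemma}\label{lem:basic}
A group of type $\cP_n$ is of type $\FP_n$, and hence of type $\F_n$ if it is finitely presented. A group of type $\F_{k+1}$ has $\cQ_k$ if and only if $\FV^{k+1}$ is polynomially bounded.
\end{lemma}

\begin{proof}
The first statement is Brown's criterion~\cite{brown2}, applied to the filtration by scale. For the second, choose equivariant chain homotopy equivalences between $C_*(\G)$ and the cellular chains of $X$. In degrees at most $k+1$ and at a fixed scale there are finitely many orbits of simplices and cells, so these maps and homotopies increase size at most linearly and keep the scale bounded. It remains to compare size with norm. A cellular $k$-cycle of norm $x$ splits into cycles with connected support, each of which has a translate of size $O(x)$. In the other direction, every component of a minimal filling meets the cycle, so a minimal filling of polynomial norm has polynomial size.
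\end{proof}

We shall use a polynomial form of the Bieri--Eckmann criterion~\cite{be}. For related weighted complexes and combination theorems, see~\cite{jr,sw}. Let $M=M_\G$ be the right $\G$-module of sequences $(m_i)_{i\in\N}$ in $\Z\G$ whose size is bounded by a polynomial in $i$. For a subgroup $A\leq\G$, the homology $H_*(A;M)$ is computed by $M\otimes_AC_*(A)$. An element of this complex is a sequence of chains in $\G$, of polynomial size, all of whose simplices are translates of finitely many simplices in $A$.

\begin{lemma}\label{lem:M}
Let $k\geq1$, and let $A\leq\G$ be finitely generated and polynomially distorted.
\begin{enumerate}
\item If $A$ has $\cQ_k$, then $H_k(A;M)=0$.
\item The natural map $H_0(A;M)\to\prod_{\N}\Z[\G/A]$ is injective.
\item If $H_k(\G;M)=0$, then $\G$ has $\cQ_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Split the $i$th term of a cycle in $M\otimes_AC_k(A)$ according to cosets of $A$. This writes it as a sum of polynomially many translates $\gamma z$. Here $\gamma$ has polynomial length, and $z$ is a cycle in $A$ of bounded scale and of polynomial size in the metric of $A$. Filling each $z$ proves (1). The same argument for reduced $0$-cycles proves (2).

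If $\cQ_k$ fails at scale $r$, then for each $l$ there is a cycle $z_l$ of scale at most $r$ and size $x_l$ that has no filling of scale at most $l$ and size at most $(x_l+2)^l$. There are finitely many chains of each size, so we may assume that the $x_l$ are distinct. The sequence with $z_l$ in position $x_l$, and zero elsewhere, is then a cycle that is not a boundary. This proves (3).
\end{proof}

\begin{prop}\label{prop:action}
Let $\G$ act cocompactly on an acyclic complex $X$ of dimension at most $2$. Assume that the stabilizer of each cell fixes it pointwise and is finitely generated and polynomially distorted. Consider the statement
\begin{itemize}
\item[$(*_k)$] $H_k(\G;M)$ is generated by the images of the groups $H_k(\G_v;M)$, where $v$ runs over the vertices of $X$.
\end{itemize}
Suppose that $X$ is a tree or that $(*_1)$ holds. If the stabilizers of $p$-cells have $\cQ_{k-p}$ for $1\leq p<k$, then $(*_k)$ holds. If in addition the vertex stabilizers have $\cQ_k$, then so does $\G$.
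\end{prop}

\begin{proof}
Consider the spectral sequence $E^1_{pq}=\bigoplus_\sigma H_q(\G_\sigma;M)\Rightarrow H_{p+q}(\G;M)$, where $\sigma$ runs over orbits of $p$-cells~\cite[VII.7]{brown1}. The top boundary map of $X$ is injective, so $E^2_{p0}=0$ for $p=\dim X>0$ by Lemma~\ref{lem:M}(2). Since $E^2_{10}=E^\infty_{10}$, the statement $(*_1)$ says that $E^2_{10}=0$. So in either case $E^2_{p0}=0$ for all $p>0$. By Lemma~\ref{lem:M}(1), the only term of total degree $k$ that can survive is $E_{0k}$. The last claim follows from parts (1) and (3) of that lemma.
\end{proof}

\begin{remark}\label{rem:star}
The statement $(*_1)$ holds if trivial words have derivations of polynomial length from a finite set of relators together with trivial words in the generators of finitely many vertex stabilizers. Indeed, a $1$-cycle of bounded scale can be replaced by a sum of loops in the Cayley graph, and a derivation expresses a loop as a sum of translates of relators.
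\end{remark}

For cycles $z',z''$ that depend on a cycle $z$, write $z'\sim z''$ if $z'-z''$ bounds a chain whose scale is bounded, and whose size is polynomial in the size of $z$, whenever the scale of $z$ is bounded. We give direct products the maximum metric.

\begin{lemma}[Products]\label{lem:product}
Let $U_1,U_2$ be of type $\cP_n$, with $n<\infty$. Then $U_1\times U_2$ is of type $\cP_n$. Moreover $z\sim z_1+z_2$ for $n$-cycles $z$ in $U_1\times U_2$, where $z_1$ and $z_2$ are the projections of $z$ to $U_1\times1$ and $1\times U_2$.
\end{lemma}

\begin{proof}
Fix a scale $r$. On each $C_*(U_i)$, let $\epsilon$ send all vertices to the vertex $1$ and vanish in positive degrees. For simplices $\sigma$ of scale at most $r$ and dimension less than $n$, define $h(\sigma)$ inductively to be a filling of $\sigma-\epsilon\sigma-h\partial\sigma$ of bounded scale and polynomial size. Set $h=0$ in higher degrees. The chain map $\phi=\mathrm{id}-\partial h-h\partial$ equals $\epsilon$ in degrees less than $n$, and fixes $n$-cycles.

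The Eilenberg--Zilber equivalence between $C_*(U_1\times U_2)$ and $C_*(U_1)\otimes C_*(U_2)$, together with its homotopies, is natural in the two sets. Hence it does not increase scale, and it increases size at most linearly. The homotopy $h\otimes\mathrm{id}+\phi\otimes h$ joins the identity to $\phi\otimes\phi$. The latter vanishes in degrees $1,\dots,n-1$ and equals $\phi\otimes\epsilon+\epsilon\otimes\phi$ in degree $n$. Both claims follow.
\end{proof}

\section{Overview and geometric intuition}\label{sec:overview}

\subsection{A $1$-dimensional example}
Let $r$ be a trivial word in a finitely generated group $U$. In $U\times U$, the diagonal copy of $r$ can be rearranged into the two coordinate copies using $O(|r|^2)$ commutators. So, modulo these small cells, the three loops satisfy the linear equation $v_0=v_1+v_2$.

Now take a finite system of such equations that has only the zero solution. Take a copy of $U$ for each variable and a direct product for each equation, and glue them together to form a group $W(U)$. Each variable is an integer combination of the equations. Therefore each copy of $r$ bounds a $2$-chain of norm $O(|r|^2)$, however large its area may be. If the system has no short cycles, then small cancellation theory shows that $U$ survives in $W(U)$.

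The additivity of the diagonal is the mechanism behind the mitotic groups of Baumslag, Dyer and Heller~\cite{bdh}. Our systems of equations are modeled on Greechie's lattices without states~\cite{greechie}. We claim no priority for the qualitative embedding theorems that this construction yields, which belong to~\cite{leary2,bm,openai}.

\subsection{Passing to higher dimensions}
By Lemma~\ref{lem:product}, the same equation holds for $n$-cycles once the cycles of lower dimension can be filled. So $W$ takes groups of type $\cP_n$ to groups of type $\cP_{n+1}$, and finitely many steps give Theorem~\ref{thm:np}.

To reach all dimensions we use a descending chain $U_0>U_1>\cdots$, in which $U_j$ is a two-generator overgroup of $W(U_{j+1})$. One induction shows that all the $U_j$ are of type $\cP_\infty$. The generators of $U_{j+1}$ are made so long in $U_j$ that a word of length $x$ involves very few levels. This keeps the word problem of $U_0$ close to that of $G$, and it is the source of the function $\omega$.

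\subsection{Recovering a finite presentation}
The group $U_0$ is given by infinitely many relations. Higman's rope trick~\cite{higman} derives such relations by conjugating a subgroup of a finitely presented group onto the graph of a homomorphism. The subgroup normally used is not of type $\FP_2$, and this creates infinitely many new $2$-cycles; compare~\cite{sapir,fz}.

We replace it by a group of type $\cP_\infty$. For each element $c$ of a free group there is a copy of an acyclic complex $L$, and the fundamental group of this copy can be killed without affecting homological fillings. This device comes from Leary~\cite{leary1} and Brown--Leary~\cite{bl}, who built on Bestvina--Brady~\cite{bb} and indexed the copies by integers. In our version the copies are permuted by automorphisms, and Mihailova's fiber product~\cite{mihailova} moves all the killed copies to a single one.

\section{The groups}\label{sec:groups}

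\begin{table}[ht]
\caption{The constructions.}\label{table}
\begin{tabular}{|c|l|l|}
\hline
Group & Construction & Role\\
\hline
$W(U)$ & powers of $U$ glued together & takes type $\cP_n$ to type $\cP_{n+1}$\\
$\Psi_\lambda(T)$ & quotient of $T*F(a,b)$ & two generators, preserves type $\cP_n$\\
$U_j$ & $\Psi_{\lambda_j}(W(U_{j+1}))$ & contains $G$, type $\cP_\infty$\\
$A$ & quotient of a free group & records a set of relations\\
$D$ & multiple HNN extension of $A$ & type $\cP_\infty$\\
$K$ & extension of $D$ by a free group & finitely presented, type $\cP_\infty$\\
$H$ & HNN extension of $K\times W(U_0)$ & the group of Theorem~\ref{thm:infty}\\
\hline
\end{tabular}
\end{table}

Three of these groups are quotients of the following kind. The lemma is a version for trees of the theorem on rotating families in~\cite{dgo}.

\begin{lemma}[Small cancellation]\label{lem:sc}
Let a group act without inversions on a tree $\cT$. Let $\cY$ be an invariant family of subtrees such that every edge lies in some member, and distinct members meet in diameter at most $\Delta$, where $\Delta\geq1$. For $Y\in\cY$ let $R_Y$ be a nontrivial subgroup preserving $Y$, with $R_{\gamma Y}=\gamma R_Y\gamma^{-1}$, whose nontrivial elements move every point of $Y$ by more than $10\Delta$. Let $N$ be the subgroup generated by all the $R_Y$.
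\begin{enumerate}
\item For each vertex $o$ and each $g\in N\setminus\{1\}$, the geodesic $[o,go]$ contains a segment $[p,q]$ that lies in some $Y\in\cY$ and satisfies $d(rp,q)\leq4\Delta$ for some $r\in R_Y\setminus\{1\}$. In particular $N$ acts freely.
\item The stabilizer of $Y$ in $N$ is $R_Y$, and $H_1(\cT/N)=\bigoplus_{Y\in\cY/N}H_1(Y/R_Y)$.
\end{enumerate}
\end{lemma}

\subsection{The groups $W(U)$}\label{sec:W}

\begin{lemma}\label{lem:system}
There is a finite system of equations, in a nonempty set $V$ of variables partitioned into \emph{atoms} and \emph{tops}, with the following properties.
\begin{enumerate}
\item Each equation is $v_0=v_1+\dots+v_m$, where $m\in\{2,3\}$, the variable $v_0$ is a top, and $v_1,\dots,v_m$ are distinct atoms.
\item The only solution in any abelian group is zero.
\item The incidence graph $\Lambda$ of variables and equations is connected, contains a cycle, and has girth at least $100$.
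\end{enumerate}
\end{lemma}

\begin{proof}
Free groups are residually finite, so the theta graph has a finite cover of girth at least $100$. This cover is cubic and bipartite. Regard its edges as unknowns, and call the lifts of one chosen edge tops and the others atoms. At each vertex write the equation saying that the top is the sum of the two atoms. At a single vertex add one further atom $e_0$ to the right side. Adding the equations in one part of the bipartition and subtracting the others gives $e_0=0$.

List the unknowns as $e_0,\dots,e_l$. Choose a finite group $Q$ with generators $\kappa_0,\dots,\kappa_l$ that satisfy no nonempty reduced relation of length at most $100$. Take one atom and one top for each element of $Q$. For each $\kappa\in Q$ write a copy of the above system, in which $e_i$ is the atom or top indexed by $\kappa\kappa_i$. Every atom plays the role of $e_0$ in some copy and so vanishes in any solution. Then so does every top.

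An embedded cycle in the incidence graph that stays in one copy has length at least $100$. Any other embedded cycle enters each copy that it visits by some $e_i$ and leaves by a different $e_{i'}$. The product of the corresponding elements $\kappa_i^{-1}\kappa_{i'}$ is a reduced relation in $Q$, no longer than the cycle. So the girth is at least $100$. Finally, pass to a connected component.
\end{proof}

Fix such a system for the rest of the paper.

\begin{definition}
For a group $U$ and a variable $v$, let $U_v$ be a copy of $U$. For an equation $E\colon v_0=v_1+\dots+v_m$, let $U_E=U^m$. Identify $U_{v_i}$ with the $i$th factor for $i\geq1$, and $U_{v_0}$ with the diagonal. This defines a graph of groups over $\Lambda$. The group $W(U)$ is the quotient of its fundamental group by the normal closure of $\pi_1\Lambda$.
\end{definition}

If $S$ is a finite generating set of $U$, then $W(U)$ is generated by the copies $S_v$. Its relations are those of the groups $U_v$ together with the finite set $\cR_W$ of relations
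\[
[s_{v_i},s'_{v_j}]=1\quad(1\leq i<j\leq m),\qquad s_{v_0}=s_{v_1}\cdots s_{v_m}\qquad(s,s'\in S),
\]
taken over all equations.

In the Bass--Serre tree $\cT$, the paths with trivial vertex labels form a copy $Y$ of the universal cover of $\Lambda$. Let $\cY$ be its set of translates, with $R_Y=\pi_1\Lambda$. If $\gamma Y$ and $Y$ share three consecutive edges, then they share a segment lying over a path $v,E,v'$ with $v\neq v'$. After multiplication by an element of $\pi_1\Lambda$, the element $\gamma$ fixes this segment. Since $U_v\cap U_{v'}=1$ in $U_E$, it follows that $\gamma\in\pi_1\Lambda$. So Lemma~\ref{lem:sc} applies with $\Delta=2$.

Thus the groups $U_v$ and $U_E$ embed in $W(U)$. Coning off each $Y/R_Y$ in $\cT/N$ gives an acyclic $2$-complex on which $W(U)$ acts cocompactly. Its cell stabilizers are trivial or conjugate to some $U_v$ or $U_E$.

\subsection{The groups $\Psi_\lambda(T)$ and $U_j$}\label{sec:Psi}
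Let $T$ be generated by $s_1,\dots,s_m$, and let $\lambda\geq1000m$. Set
\[
w_i=\prod_{k=i\lambda+1}^{(i+1)\lambda}ab^k,\qquad
\Psi_\lambda(T)=\langle\, T,a,b\mid s_i=w_i\ (1\leq i\leq m)\,\rangle .
\]
View $T*F(a,b)$ as a graph of groups with one vertex and two loops. Let $\cY$ consist of the axes of the conjugates of the $s_i^{-1}w_i$, and let $R_Y$ be the corresponding cyclic groups. Put $\Delta=2(m+1)\lambda+1$. A segment of an axis that is longer than $\Delta$ reads some $ab^ka$, and this determines the axis because edge stabilizers are trivial. Also $|w_i|\geq\lambda^2\geq100\Delta$. So Lemma~\ref{lem:sc} applies. As before, $T$ embeds, and $\Psi_\lambda(T)$ acts cocompactly on an acyclic $2$-complex. The only nontrivial cell stabilizers are vertex stabilizers conjugate to $T$.

Now let $G$ be generated by a finite set $S_G$, put $S=S_G\cup\{a,b\}$, and fix a variable $v_*$. Let $U$ be the quotient of $G*F(a,b)$ by a normal subgroup $\mathcal N$. Then $\Psi_\lambda(W(U))$, formed with the $m=|V||S|$ generators of $W(U)$, is again a quotient of $G*F(a,b)$: send $G$ to its image in $U_{v_*}$, and send $a,b$ to the two new letters. Call the kernel $\Phi_\lambda(\mathcal N)$. The presentations show that $\Phi_\lambda$ preserves inclusions and ascending unions. If $\mathcal N\cap G=1$, then $\Phi_\lambda(\mathcal N)\cap G=1$.

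\begin{definition}\label{def:U}
Given integers $\lambda_0,\lambda_1,\ldots\geq1000|V||S|$, let $U_j$ be the quotient of $G*F(a,b)$ by the ascending union $\bigcup_{l\geq j}\Phi_{\lambda_j}\Phi_{\lambda_{j+1}}\cdots\Phi_{\lambda_l}(1)$.
\end{definition}

By the preceding remarks, $G$ embeds in each $U_j$, and
\begin{equation}\label{eq:fixed}
U_j=\Psi_{\lambda_j}(W(U_{j+1})).
\end{equation}

\subsection{The complex $L$}
For each equation $E\colon v_0=v_1+\dots+v_m$ take an ordered $m$-simplex. Label its edge $(i-1,i)$ by $v_i$ and its edge $(0,m)$ by $v_0$. Identify all vertices, and identify edges with equal labels. The result is a simplicial set $\Sigma$ with fundamental group
\[
\Pi=\langle\, V\mid v_0=v_1\cdots v_m\text{ for each }E\,\rangle .
\]
This group is perfect, by Lemma~\ref{lem:system}(2).

\begin{lemma}
There is a finite, acyclic, aspherical simplicial $2$-complex $L_0$, with hyperbolic fundamental group and compatibly ordered simplices, and a simplicial map $L_0\to\Sigma$ that is surjective on fundamental groups.
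\end{lemma}

\begin{proof}
We follow Rips~\cite{rips}. Add to $V$ two generators $a,b$ that map to $1\in\Pi$. For each generator choose a word that is trivial in $\Pi$ and has exponent sum $1$ in that generator and $0$ in the others. Before each letter insert a product of words $a^kb^ka^{-k}b^{-k}$, with $k$ running over long disjoint intervals. This gives a $C'(1/6)$ presentation without proper powers, whose exponent matrix is the identity. Its complex is aspherical and acyclic, and its group is hyperbolic and maps onto $\Pi$. After triangulation and repeated barycentric subdivision, the map to $\Sigma$ is homotopic to a simplicial one~\cite[III.4]{gj}.
\end{proof}

Let $L$ be $L_0$ with each edge divided into $100$ edges, oriented by the ordering. We still call its $2$-cells \emph{triangles}. Let the first of each $100$ edges map to $\Sigma$ as the old edge did, and let the others be degenerate.

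For $g\in U$, assign to the edge $(i,i')$ of the simplex $E$ the element of $U_E$ that has $g$ in the coordinates $i+1,\dots,i'$ and $1$ elsewhere. In this way each edge $j$ of $L$, with endpoints $j^-$ and $j^+$, receives a homomorphism $\iota_j\colon U\to W(U)$. These have two properties.
\begin{itemize}
\item[(L1)] For each triangle $\sigma$ there are an equation $E$ and a function $h$ from the vertices of $\partial\sigma$ to $\{0,\dots,m\}$ such that, for $j$ in $\partial\sigma$, we have $h(j^-)\leq h(j^+)$, and $\iota_j(g)\in U_E$ has $g$ in the coordinates $h(j^-)+1,\dots,h(j^+)$ and $1$ elsewhere.
\item[(L2)] For each variable $v$ there is a based loop $\gamma_v$ in $L$, independent of $U$, along which the product of the $\iota_j(g)^{\pm1}$ is $g_v$ for every $g\in U$. Any loop mapping to $v\in\Pi$ will do.
\end{itemize}

\subsection{The groups $A$, $D$, $K$ and $H$}\label{sec:ADKH}
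Let $U$ be a finitely generated subgroup of a finitely presented group $B$. Write $B=F/J$, where $F$ is free on a finite set $S$ that contains a generating set $S'$ of $U$. Then $U=F'/J'$, where $F'=F(S')$ and $J'=J\cap F'$.

Let $\Omega$ be the graph with the same vertices as $L$, which has, for each edge $j$ of $L$, an edge $q_j$ from $j^-$ to $j^+$ and loops $s_j$ ($s\in S$) at $j^-$. For $c\in F$ let $c_j$ be the copy of the reduced word $c$ in these loops. For an edge path $\gamma$ in $L$, let $\gamma[c]$ be the path in $\Omega$ obtained by replacing each $j$ with $c_jq_j$.

\begin{definition}
The group $A$ is the quotient of $\pi_1\Omega$ by the relators
\[
\partial\sigma[c]\quad(\sigma\text{ a triangle},\ c\in F),\qquad
\gamma[c]\quad(\gamma\text{ a loop in }L,\ c\in J).
\]
To form $D$, add a loop $\theta_{\sigma,s,u}$ at each vertex $u$ of each triangle $\sigma$, for each $s\in S$. In addition to the relators of $A$, impose the relations
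\begin{equation}\label{eq:theta}
\theta_{\sigma,s,j^-}^{-1}\;s'_j\;\theta_{\sigma,s,j^-}=s'_j,\qquad
\theta_{\sigma,s,j^-}^{-1}\;q_j\;\theta_{\sigma,s,j^+}=s_jq_j
\qquad(j\text{ in }\partial\sigma,\ s,s'\in S).
\end{equation}
Define $\Omega'$, $A'$ and $D'$ in the same way from $S'$ and $J'$.
\end{definition}

We work with edge paths, which become words when a maximal tree of $q$-edges is collapsed. For $c\in F$ let $\theta_{\sigma,c,u}$ be the copy of $c$ in the loops $\theta_{\sigma,s,u}$. Then~\eqref{eq:theta} holds with $c$ in place of $s$. The group $F\times F$ acts on paths by
\[
\varphi_{e,f}\colon\quad s_j\mapsto(ese^{-1})_j,\qquad q_j\mapsto(ef^{-1})_jq_j,\qquad
\theta_{\sigma,s,u}\mapsto\theta_{\sigma,fsf^{-1},u}.
\]
Substitution shows that $\varphi_{e,f}$ respects~\eqref{eq:theta} and sends $\gamma[c]$ to $\gamma[ecf^{-1}]$. So it is an automorphism of $D$ whenever $ef^{-1}\in J$.

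\begin{definition}
Let $F_0$ be the free group on the pairs $(s,s)$, for $s\in S$, and $(r,1)$, for $r$ in a finite set of defining relators of $B$. It acts on $D$ through $\varphi$. Set $K=D\rtimes F_0$.
\end{definition}

Define $\pi\colon D'\to W(U)$ by $\pi(s_j)=\iota_j(s)$ and $\pi(q_j)=1$, and, in the notation of (L1), let $\pi(\theta_{\sigma,s,u})\in U_E$ have $s$ in the first $h(u)$ coordinates and $1$ elsewhere. By (L1) this respects~\eqref{eq:theta} and kills each $\partial\sigma[c]$. It also kills $\gamma[c]$ for $c\in J'$, so it is a homomorphism. Lemma~\ref{lem:D} will show that $D'$ embeds in $D$.

\begin{definition}
The group $H$ is the HNN extension
\[
H=\langle\, K\times W(U),\ \tau\mid \tau(d,1)\tau^{-1}=(d,\pi(d))\text{ for }d\in D'\,\rangle .
\]
\end{definition}

\section{Lower bounds}\label{sec:lower}

In this section we assume Theorem~\ref{thm:np}.

\begin{proof}[Proof of Theorem~\ref{thm:indep}]
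We may assume that $f$ is nondecreasing. Choose $g\colon\N\to\N$ with $g(1)=1$ and $g(i)\geq\max\{2g(i-1)^2,f(2^{i+1})\}$ for $i\geq2$, such that $g(i)$ can be computed in time polynomial in $g(i)$. Following P.~Hall, let $G_0$ be the extension of
\[
\langle\, c,\ a_i\ (i\in\Z)\mid c\text{ central},\ [a_i,a_j]=c^{g(j-i)}\ (i<j)\,\rangle
\]
by the shift $a_i\mapsto a_{i+1}$. It is a finitely generated central extension of $\Z\wr\Z$ by the infinite cyclic group $\langle c\rangle$, and $c^{g(i)}$ has length $O(i)$.

Membership in $\langle c\rangle$ is decidable in polynomial time. A word of length $x$ lying in $\langle c\rangle$ can be collected into $c^{\sum n_ig(i)}$, with $i\leq x$ and $\sum|n_i|\leq x^2$. Let $i$ be the largest index with $n_i\neq0$. If $g(i)>x^4$, then the last term dominates and the sum is nonzero. Otherwise the sum can be evaluated directly. So $G_0$ has polynomial time word problem.

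Put $\G_0=\langle c\rangle$. Let $B_0$ be the group given by Theorem~\ref{thm:np} for $G_0$, and for $k\geq1$ let $B_k$ be the group given by that theorem for $\G_k$, where
\[
\G_{k+1}=\langle\, B_k,s\mid [s,\G_k]=1\,\rangle .
\]
All these groups are of type $\F_{n+1}$. The word problem of $\G_1$ is in $\NP$ by Britton's lemma, since membership of an element of $B_0$ in $\langle c\rangle$ is certified by a word of linear length in $G_0$. For $k\geq1$, the subgroup $\G_k$ is undistorted in $B_k$, which has polynomial $\delta^{(1)}$. A subword lying in $\G_k$ can therefore be commuted with $s$ at polynomial cost, so $\G_{k+1}$ has polynomial $\delta^{(1)}$. Inductively, then, every time bound used can be taken to be a polynomial.

We claim that $\G_k$ has $\cQ_l$ for $1\leq l\leq n$ with $l\neq k$. For $l=1$ this has just been shown. For $l\geq2$ use the exact sequence
\[
H_l(B_k;M)\to H_l(\G_{k+1};M)\to H_{l-1}(\G_k;M),\qquad M=M_{\G_{k+1}} .
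\]
The retract $B_k$ is undistorted, so the left term vanishes by Lemmas~\ref{lem:basic} and~\ref{lem:M}. If $k\geq1$ and $l\neq k+1$, the right term vanishes by induction. If $k=0$ it vanishes because $\G_0\cong\Z$ fixes no nonzero element of $M$. This proves the claim.

Next we construct $k$-spheres $z_{k,i}$ for $\G_k$, of volume polynomial in $i$, such that every chain filling $z_{k,i}$ has norm at least $g(i)$. Start with $z_{0,i}=\{1,c^{g(i)}\}$. Build a classifying space for $\G_{k+1}$ by attaching $K(\G_k,1)\times[0,1]$ to $K(B_k,1)$. In the universal cover, cap both ends of $z_{k,i}\times[0,1]$ with balls of polynomial volume in the adjacent vertex spaces, and call the result $z_{k+1,i}$. The part of any filling of $z_{k+1,i}$ that lies in the given edge space has the form $y\times[0,1]$ with $\partial y=\pm z_{k,i}$. So its norm is at least $g(i)$.

Since $g(i)\geq f(2^{i+1})$, we get $\delta^{(k)}_{\G_k}\succeq f$. Now take the free product of the $\G_k$ for $k\in I$. The lower bounds persist because the factors are retracts. The upper bounds persist by Proposition~\ref{prop:action} and~\eqref{eq:hurewicz}, and, for $\delta^{(1)}$ and the word problem, by the normal form theorem.
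\end{proof}

\section{Upper bounds for $W(U)$ and $U_j$}\label{sec:upper}

\begin{lemma}\label{lem:dehnW}
Let $U$ be generated by a finite set $S$. The subgroups $U_v$ and $U_E$ are undistorted in $W(U)$. Every trivial word of length $x$ in $W(U)$ has a derivation from $\cR_W$ and trivial words in the groups $U_v$, of length bounded by a polynomial in $x$ that depends only on $|S|$.
\end{lemma}

\begin{proof}
Represent elements by edge paths in $\Lambda$ with a label from the vertex group at each vertex. The \emph{weight} of such a path is the sum of the lengths of its labels. The inclusions $U_v\to U_E$ are isometric for the maximum metric. A word of length $x$ gives a closed path, at any chosen base vertex, with $O(x)$ edges and weight at most $x$. Suppose that it represents an element of the base vertex group in $W(U)$. We show that, if there are any edges, their number can be reduced without increasing the weight.

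If the lifted path in $\cT$ backtracks, delete the two edges and multiply the three adjacent labels. Otherwise the lift is a geodesic $[o,go]$ with $g\in N\setminus\{1\}$. By Lemma~\ref{lem:sc}(1), after trimming at most one edge from each end, it contains a segment of length at least $90$ that lies in a member of $\cY$ and whose ends lie over variables at distance at most $10$ in $\Lambda$.

Let $p_0,\dots,p_r$ be the variables along this segment. Move the labels at $p_1,\dots,p_{r-1}$ into adjacent equation vertices. Since the segment is a translate of one with trivial labels, the label between $p_{i-1}$ and $p_i$ is now $g_i=u_{i-1}^{-1}u_i$, for certain $u_i\in U_{p_i}$. Replace the segment by $u_0^{-1}$, then a path of at most $10$ edges with trivial labels, and then $u_r$.

We check the weight. If $p_i$ is an atom, then some coordinate of $g_i$ is $u_{i-1}^{-1}$, so $|u_{i-1}|\leq|g_i|$. If $p_1$ is a top, then $p_2$ is an atom, and $|u_0|\leq|g_1|+|u_1|\leq|g_1|+|g_2|$. So in either case $|u_0|\leq|g_1|+|g_2|$. By symmetry $|u_r|\leq|g_{r-1}|+|g_r|$, and the weight has not increased.

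After $O(x)$ steps only a single label remains, of length at most $x$. This proves the first claim. Each step uses $O(x)$ relations of length $O(x)$ in vertex groups. Modulo $\cR_W$, a relation in $U_E$ can be sorted at polynomial cost into one relation in each factor. This proves the second claim.
\end{proof}

\begin{prop}\label{prop:raise}
If $U$ is of type $\cP_n$ with $n<\infty$, then $W(U)$ is of type $\cP_{n+1}$.
\end{prop}

\begin{proof}
Apply Proposition~\ref{prop:action} to the complex of Section~\ref{sec:W}. The stabilizers are of type $\cP_n$ by Lemma~\ref{lem:product}. They are undistorted, and $(*_1)$ holds, by Lemma~\ref{lem:dehnW} and Remark~\ref{rem:star}. So $(*_k)$ holds for all $k\leq n$, and $W(U)$ is of type $\cP_n$.

For an $n$-cycle $z$ in $U$, let $z_v$ be its copy in $U_v$. Lemma~\ref{lem:product} gives $z_{v_0}\sim z_{v_1}+\dots+z_{v_m}$ for each equation. By Lemma~\ref{lem:system}(2), each variable is an integer combination of the equations, so $z_v\sim0$ in $W(U)$. By Lemma~\ref{lem:product} again, $z\sim0$ in $W(U)$ for all $n$-cycles $z$ in a group $U_E$. Splitting by cosets as in Lemma~\ref{lem:M}, we see that $H_n(U_v;M)$ and $H_n(U_E;M)$ map to zero in $H_n(W(U);M)$. By $(*_n)$ this last group vanishes, so $W(U)$ has $\cQ_n$.
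\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:np}]
Take $B\geq G$ from Theorem~\ref{thm:bors}, and apply $W$ to it $n$ times. The resulting group is finitely presented, and it is of type $\cP_{n+1}$ by Proposition~\ref{prop:raise}. Lemma~\ref{lem:basic} and~\eqref{eq:hurewicz} give the finiteness property and the polynomial bounds. Lemma~\ref{lem:dehnW} shows that $G$ is undistorted and gives the bound on $\delta^{(1)}$. For the converse in the last statement, a van Kampen diagram of polynomial area is a certificate of triviality.
\end{proof}

\begin{lemma}\label{lem:dehnPsi}
Give $\Psi_\lambda(T)$ the generators $s_1,\dots,s_m,a,b$.
\begin{enumerate}
\item Every trivial word of length $x$ has a derivation from the relators $s_i^{-1}w_i$ and trivial words in $T$, of length bounded by a polynomial in $x$ that is independent of $T$ and $\lambda$. If $x<\lambda$, then the word is trivial in $T*F(a,b)$.
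\item If $T$ is of type $\cP_n$, then so is $\Psi_\lambda(T)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a word that represents an element of $T$, and reduce it in the free product. If letters $a$ or $b$ remain, then by Lemma~\ref{lem:sc}(1) it has a subword that agrees, up to relations of $T$, with a part of a cyclic word $(s_i^{-1}w_i)^{\pm1}$ containing all but $4\Delta$ of its letters $a,b$. This is impossible if $x<\lambda$. The complementary part has at most $4\Delta+1$ letters, so substituting it shortens the word. This proves (1), and shows that $T$ is undistorted. Part (2) follows from Proposition~\ref{prop:action} and Remark~\ref{rem:star}.
\end{proof}

\begin{prop}\label{prop:U}
The groups $U_j$ are of type $\cP_\infty$. If $t$ and $\omega$ are as in Theorem~\ref{thm:infty}, then the $\lambda_j$ can be chosen so that $U_0$ has time bound $Ct(x^{\omega(x)})^C$ for some $C$.
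\end{prop}

\begin{proof}
All the $U_j$ are finitely generated. If all of them are of type $\cP_n$, then all of them are of type $\cP_{n+1}$, by~\eqref{eq:fixed}, Proposition~\ref{prop:raise} and Lemma~\ref{lem:dehnPsi}(2).

By Lemmas~\ref{lem:dehnW} and~\ref{lem:dehnPsi} there is an integer $c\geq2$, depending only on $|S|$, with the following property. A list of trivial words in $U_j$, of total length at most $y$ with $y\geq2$, has derivations of total length at most $y^c$ from $\cR_W$, the relators of $\Psi_{\lambda_j}$, and copies of trivial words in $U_{j+1}$. If $y<\lambda_j$, then the words are already trivial in $G*F(a,b)$, because $G$ embeds in $W(U_{j+1})$.

Let $x_j$ be the least $x\geq2$ with $\omega(x)\geq c^{j+1}$. Fix a machine that writes down $\max\{x_j^{c^j},1000|V||S|\}$ in unary on input $j$, and let $\lambda_j$ be its running time. Then $\lambda_j$ is at least this maximum, and can be computed in time polynomial in $\lambda_j$.

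Consider the following nondeterministic procedure. At stage $j$ it holds a list of words, and at stage $0$ the list is the input word. Either it verifies that the words are trivial in $G*F(a,b)$ and accepts, or it guesses and checks derivations as above and passes to stage $j+1$ with the words attributed to $U_{j+1}$. It accepts only words that are trivial in $U_0$.

For a trivial word of length $x\geq2$, the list at stage $j$ can be taken to have total length at most $x^{c^j}$. It is necessary to go on to stage $j+1$ only if $x^{c^j}\geq\lambda_j$. In that case $x\geq x_j$, and so $c^{j+1}\leq\omega(x)$. Hence there is an accepting run with at most $\omega(x)$ stages, in which all lists and derivations have length at most $x^{\omega(x)}$. This gives the time bound.
\end{proof}

\section{Upper bounds for $D$, $K$ and $H$}\label{sec:fp}

We return to the notation of Section~\ref{sec:ADKH}. The goal of this section is a Higman embedding that preserves type $\cP_\infty$.

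\begin{theorem}\label{thm:fp}
A group $U$ of type $\cP_\infty$ with time bound $t$ embeds in a finitely presented group $H$ of type $\cP_\infty$, with $\delta^{(1)}_H(x)\leq t(x^C)^C$ for some $C$ and all large $x$.
\end{theorem}

\subsection{Taut paths}
For $c\in F$, let $L_c$ be $L$ if $c\in J$, and the universal cover of $L$ otherwise. Each $L_c$ is acyclic. Its $1$-skeleton is a simplicial graph with each edge divided into $100$ parts. So it has girth $300$, and the boundary of each triangle is isometrically embedded in it.

Let $\cT$ be the universal cover of $\Omega$ with all edges other than the $q$-edges collapsed. The map $\gamma\mapsto\gamma[c]$ embeds the universal cover of the graph $L^{(1)}$ as a subtree $Y_c$ of $\cT$. Let $\cY$ consist of the translates of all the $Y_c$, and let $R_{Y_c}$ be the image of $\pi_1(L_c^{(1)})$.

Consider three consecutive edges of a translate of $Y_c$, of which the middle one lies over $q_j$. The reduced path that joins this edge to its neighbor on the side of $j^-$ reads $c_j$, or $c_{j'}^{-1}c_j$ with $j'\neq j$. So the three edges determine $c$. They then determine the translate, because $\pi_1\Omega$ acts freely on edges and $\pi_1(L^{(1)})$ acts transitively on the lifts of $q_j$ in $Y_c$. This also shows that the stabilizer of $Y_c$ is the image of $\pi_1(L^{(1)})$. Thus Lemma~\ref{lem:sc} applies with $\Delta=2$, and $A=\pi_1\Omega/N$. Trimming an edge from each end of the segment in part (1) of that lemma gives the following.
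\begin{itemize}
\item[$(\dagger)$] Every nonempty reduced loop in $\Omega$ that is trivial in $A$ contains a subpath $\gamma[c]$, where $\gamma$ is reduced, $|\gamma|\geq290$, and the ends of a lift of $\gamma$ to $L_c$ are at distance at most $10$.
\end{itemize}

Call a reduced path in $\Omega$ \emph{taut} if, for each of its subpaths of the form $\gamma[c]$, the path $\gamma$ lifts to a geodesic in $L_c^{(1)}$. Any path can be \emph{tightened} to a taut path that equals it in $A$, by reducing it and replacing such paths $\gamma$ by geodesics. Each step shortens the path and does not increase the number of $q$-edges.

Let $\Omega_\sigma\subset\Omega$ consist of the $q_j$ and $s_j$ with $j$ in $\partial\sigma$, and let $A_\sigma$ be the quotient of $\pi_1\Omega_\sigma$ by all the $\partial\sigma[c]$. A path in $\Omega_\sigma$ can be tightened within $\Omega_\sigma$ using relations of $A_\sigma$. A path in $\Omega'$ can be tightened within $\Omega'$ using relations of $A'$. By $(\dagger)$, a taut loop that is trivial in $A$ is empty. So $A_\sigma$ and $A'$ embed in $A$.

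\begin{lemma}\label{lem:taut}
Suppose that a taut path $w$ equals $w'p$ in $A$, where $w'$ lies in $\Omega'$ and $p$ lies in $\Omega_\sigma$. Then $w$ is a path in $\Omega'$ followed by a path in $\Omega_\sigma$. If $w'$ is omitted, then $w$ lies in $\Omega_\sigma$. If $p$ is omitted, then $w$ lies in $\Omega'$.
\end{lemma}

\begin{proof}
Unless $w'$ is omitted, remove the longest initial segment of $w$ in $\Omega'$ and absorb it into $w'$. Unless $p$ is omitted, remove the longest terminal segment in $\Omega_\sigma$ and absorb it into $p$. Suppose that what remains, still called $w$, is nonempty. Tighten $w'$ and $p$. The loop $w'^{-1}wp^{-1}$ is reduced, so it contains a path $\gamma[c]$ as in $(\dagger)$. This path does not lie within any one of the three taut parts.

If $\gamma[c]$ has an edge in $w'^{-1}$, then it contains the first edge of $w$, so $c\notin F'$. No complete block $(c_jq_j)^{\pm1}$ then lies in $w'^{-1}$, and we delete the first edge of $\gamma$. In every case $\gamma[c]$ now lies in $wp^{-1}$, we have $|\gamma|\geq289$, and the ends of a lift of $\gamma$ are at distance at most $11$.

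The path $\gamma[c]$ must have edges in both $w$ and $p^{-1}$. The last edge of $w$ is not in $\Omega_\sigma$, while the next edge is, so the junction falls between two blocks. Hence the lift of $\gamma$ is a concatenation $\gamma_1\gamma_2$ of geodesics, where $\gamma_2$ runs along a lifted triangle $\partial\sigma$, and the last edge of $\gamma_1$ is not in this triangle. Their lengths differ by at most $11$, and $|\gamma_2|\leq150$. Therefore $139\leq|\gamma_1|\leq161$.

Followed backwards, $\gamma_1$ leaves the triangle at a corner, and after $100$ edges it is at distance $100$ from the triangle. It ends within distance $11$ of the triangle. So $|\gamma_1|\geq189$, a contradiction.
\end{proof}

\subsection{The group $D$}
The substitution $\alpha_s\colon q_j\mapsto s_jq_j$ on $\Omega_\sigma$ sends $\partial\sigma[c]$ to $\partial\sigma[cs]$, so it induces an automorphism of $A_\sigma$. Thus $D$ is a multiple HNN extension of $A$, with edge group $A_\sigma$ and automorphism $\alpha_s$ for each pair $(\sigma,s)$. A \emph{pinch} is a subpath $\theta_{\sigma,s,u}^{\mp1}w\theta_{\sigma,s,u'}^{\pm1}$, where $w$ lies in $\Omega$ and equals a path of $\Omega_\sigma$ in $A$.

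Let $\cR_D$ be the finite set consisting of the relations~\eqref{eq:theta} and the relators $\partial\sigma[1]$. Fix loops $\gamma_1,\dots,\gamma_l$ that generate $\pi_1(L^{(1)})$.

\begin{lemma}\label{lem:D}
\begin{enumerate}
\item Trivial loops in $D$ have derivations of polynomial length from $\cR_D$ and the relators $\gamma_i[c]$ with $c\in J$.
\item The groups $D$ and $D'$ are of type $\cP_\infty$.
\item The group $D'$ embeds in $D$ and is polynomially distorted.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Start with a path of length $x$. Given a pinch, tighten $w$. By Lemma~\ref{lem:taut} it then lies in $\Omega_\sigma$, and we replace the pinch by $\alpha_s^{\pm1}(w)$. This does not increase the number of $q$-edges, and it increases the length by at most that number. So all pinches can be removed through paths of length $O(x^2)$. If the path is a trivial loop, then no $\theta$-edge remains, by Britton's lemma, and tightening finishes the derivation.

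Each tightening step uses a relator $\gamma[c]$ of polynomial length, where $\gamma$ lifts to a loop in $L_c$. If $c\in J$, write $\gamma$ in terms of the $\gamma_i$. Otherwise $\gamma$ is null-homotopic in $L$, with linear area since $\pi_1L$ is hyperbolic. So it remains to derive $\partial\sigma[c]$ from $\cR_D$ at polynomial cost. This is done by conjugating $\partial\sigma[1]$ by $\theta_{\sigma,c,u}$.

(2) Let $X_A$ be $\Omega$ with a disk attached along each $\partial\sigma[c]$, and consider its cover with deck group $A$. The lifts of the loops $s_j$ form trees, and collapsing these turns the $1$-skeleton into $\cT/N$. The $2$-cells fill out each $Y/R_Y$ to a copy of the corresponding $L_c$. By Lemma~\ref{lem:sc}(2), this cover is acyclic. The same argument, with $L$ replaced by a single triangle, shows that the $A_\sigma$-cover of the subcomplex $X_\sigma=\Omega_\sigma\cup\{\text{disks }\partial\sigma[c]\}$ is acyclic.

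Attach to $X_A$ the mapping torus of $\alpha_s\colon X_\sigma\to X_\sigma$ for each $(\sigma,s)$. The $D$-cover of the result is a tree of acyclic spaces, so it is acyclic. Let $X_D$ be the finite subcomplex consisting of the $1$-skeleton and the $2$-cells of $\cR_D$. For each $\sigma$, the cells outside $X_D$ are the disks $\partial\sigma[c]$ with $c\neq1$, and one $3$-cell joining $\partial\sigma[c]$ to $\partial\sigma[cs]$ for each $c$ and $s$. These correspond to the non-identity vertices and to the edges of the Cayley tree of $F$. Pairing each edge with its endpoint farther from $1$ shows that the relative boundary map over $\Z D$ is triangular and invertible. Hence the $D$-cover of $X_D$ is acyclic.

For $c\in J$, the loop $\gamma_i[c]$ lies in a copy of the acyclic complex $L$. As a cycle it is therefore a sum of boundedly many nearby loops $\partial\sigma[c]$, each of which has a polynomial derivation from $\cR_D$. Together with (1), this shows that $D$ has $\cQ_1$. Proposition~\ref{prop:action}, applied to the free action on the $D$-cover of $X_D$, now shows that $D$ is of type $\cP_\infty$. Nothing here used a finite presentation of $F/J$, so the same proof applies to $D'$.

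(3) By Lemma~\ref{lem:taut}, a path of $\Omega'$ that equals a path of $\Omega_\sigma$ in $A$ tightens into $\Omega'\cap\Omega_\sigma$. So a path with no pinch in $D'$ has none in $D$. Since $A'$ embeds in $A$, the group $D'$ embeds in $D$.

Take a path of length $x$ that represents an element of $D'$, and remove its pinches as in (1). Compare it with a path over $D'$ that has no pinch. By Britton's lemma, the first $\theta$-edges of the two paths have the same $\sigma$, the same $s\in S'$ and the same sign, and the segments preceding them differ by a path in $\Omega_\sigma$. Tighten the first segment. By Lemma~\ref{lem:taut} it becomes a path in $\Omega'$ followed by a path in $\Omega_\sigma$. Push the latter across the $\theta$-edge, and repeat with the part of the path beyond that edge. The last segment tightens into $\Omega'$. There are at most $x$ pushes, and each adds at most $x$ edges. We obtain a path over $D'$ of length $O(x^2)$.
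\end{proof}

\subsection{The groups $K$ and $H$}
Call a function \emph{controlled} if it is at most $(x+\delta^{(1)}_B(x^C))^C$ for some $C$ and all large $x$.

\begin{lemma}\label{lem:K}
The group $K$ is finitely presented and of type $\cP_\infty$, and $\delta^{(1)}_K$ is controlled. The subgroup $D$ is polynomially distorted in $K$.
\end{lemma}

\begin{proof}
As relators take $\cR_D$, the loops $\gamma_i[1]$, and the relations that describe the action of the generators of $F_0$ on the generators of $D$. A word of length $y$ in $F_0$ acts as $\varphi_{e,f}$ with $|e|,|f|=O(y)$, so it sends each edge to a path of length $O(y)$. Hence a word of length $x$ can be rewritten, at polynomial cost, as a word of length $O(x^2)$ in $D$ followed by a word in $F_0$. This proves the distortion claim. Proposition~\ref{prop:action}, applied to the action on the Cayley tree of $F_0$, shows that $K$ is of type $\cP_\infty$.

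By Lemma~\ref{lem:D}(1), it remains to derive $\gamma_i[c]$ for $c\in J$. A derivation of $c$ from the relators of $B$ expresses $(c,1)$ as a word in the pairs $(s,s)$ and $(r,1)$, whose length is a controlled function of $|c|$. Conjugation by this word takes $\gamma_i[1]$ to $\gamma_i[c]$. By the first paragraph, the cost is polynomial in the length of the word.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fp}]
Take $B\geq U$ from Theorem~\ref{thm:bors}, and form $H$. It contains $W(U)$, and hence $U$.

Killing $W(U)$ and $\tau$ gives a retraction $H\to K$. Suppose that a word of length $x$ represents an element of $K\times W(U)$, and remove its $\tau$-letters by Britton's lemma. Each step exchanges $(d,1)$ and $(d,\pi(d))$ for some $d\in D'$. This element $d$ is the image under the retraction of a subword of the original word. So $|d|_K\leq x$, and $d$ has polynomial length in $D'$ by Lemmas~\ref{lem:D} and~\ref{lem:K}. There are at most $x$ steps, so all the words that occur have polynomial length.

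It follows that $K\times W(U)$ and $D'$ are polynomially distorted in $H$. Both are of type $\cP_\infty$, by Proposition~\ref{prop:raise} and Lemmas~\ref{lem:product}, \ref{lem:D} and~\ref{lem:K}. By Proposition~\ref{prop:action}, so is $H$.

Let $\cR_H$ be the finite set consisting of the relators of $K$, the set $\cR_W$, the commutators of generators of $K$ with generators of $W(U)$, and the relations $\tau d\tau^{-1}=d\,\pi(d)$ for generators $d$ of $D'$. Here $\pi(d)$ is written as the word given by the formulas defining $\pi$. By the reduction just described and Lemma~\ref{lem:dehnW}, it suffices to derive the copies $c_v$ of words $c\in J'$ from $\cR_H$ with controlled area.

Let $d$ be the word $\gamma_v[c]$, with $\gamma_v$ as in (L2). It has length $O(|c|)$ and is trivial in $K$, with controlled area. The relation $\tau d\tau^{-1}=d\,\pi(d)$ has quadratic area over $\cR_H$. So the word $\pi(d)$ is trivial, with controlled area. Now apply (L2) to the free group $F'$ in place of $U$. It shows that $\pi(d)=c_v$ holds in $W(F')$, whose only relators are $\cR_W$. By Lemma~\ref{lem:dehnW} this equality has polynomial area.

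Thus $\cR_H$ presents $H$, and $\delta^{(1)}_H$ is controlled. The bound on $\delta^{(1)}_B$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:infty}]
Put $\omega'(y)=\lceil\,\omega(\lceil\log_2(y+1)\rceil)^{1/2}\,\rceil$. This function is computable, nondecreasing and unbounded, and for every $C$ we have $C\omega'(x^C)\leq\omega(x)$ for all large $x$. Apply Proposition~\ref{prop:U} with $\omega'$, and then apply Theorem~\ref{thm:fp} to $U_0$. We obtain a finitely presented group $H\geq G$ of type $\cP_\infty$ that satisfies (2). By Lemma~\ref{lem:basic} and~\eqref{eq:hurewicz}, it is of type $\F_\infty$ and satisfies (1).
\end{proof}

\section{Proof of the small cancellation lemma}\label{sec:sc}

We prove Lemma~\ref{lem:sc} by the windmill method of~\cite{dgo}, which is especially simple in a tree.

\subsection{Strategy}
Fix the vertex $o$. We construct increasing subtrees $Z_i$ and subfamilies $\cY_i\subset\cY$, starting from $Z_0=\{o\}$ and $\cY_0=\emptyset$. Let $N_i$ be generated by the $R_Y$ with $Y\in\cY_i$. We maintain the following conditions.
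\begin{itemize}
\item[(a)] Both $Z_i$ and $\cY_i$ are $N_i$-invariant, and $Z_i$ contains the members of $\cY_i$.
\item[(b)] The group $N_i$ acts freely on $\cT$ and satisfies conclusion (1) at $o$. It is the free product of the $R_Y$, for $Y$ in a subset of $\cY_i$ that meets every $N_i$-orbit.
\item[(c)] Every $Y\notin\cY_i$ meets $Z_i$ in diameter at most $2\Delta$.
\end{itemize}
Let $\cA$ be the set of $Y\notin\cY_i$ that meet $Z_i$, and let $Z$ be the union of $Z_i$ and the members of $\cA$. Let $N_{i+1}$ be generated by $N_i$ and the $R_Y$ with $Y\in\cA$. Put $Z_{i+1}=N_{i+1}Z$ and $\cY_{i+1}=N_{i+1}(\cY_i\cup\cA)$. Then $Z_{i+1}$ is a subtree, and (a) holds.

\subsection{Projections}
For $Y\in\cA$, let $Z^Y$ be the union of $Z_i$ and the other members of $\cA$, and put $P_Y=Y\cap Z^Y$. If $Y$ meets another $Y'\in\cA$, then $Y\cap Y'\cap Z_i$ is nonempty, by Helly's property for trees. So $P_Y$ lies within $\Delta$ of $Y\cap Z_i$, and has diameter at most $4\Delta$.

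An element of $N_i$ that preserves $Y\in\cA$ preserves the bounded tree $Y\cap Z_i$, so it fixes a point and is trivial. Thus $N_i$ acts freely on $\cA$, and the abstract group
\[
N'=\bigl(\mathop{*}_{Y\in\cA}R_Y\bigr)\rtimes N_i
\]
is the free product of $N_i$ and one $R_Y$ from each orbit. It maps onto $N_{i+1}$.

Write $g\in N'\setminus N_i$ as $r_1\cdots r_mh$, where $h\in N_i$, $r_k\in R_{Y'_k}\setminus\{1\}$, and consecutive $Y'_k\in\cA$ are distinct. Put $g_k=r_1\cdots r_k$ and
\[
Y_k=g_{k-1}Y'_k=g_kY'_k,\qquad P_k^-=g_{k-1}P_{Y'_k},\qquad P_k^+=g_kP_{Y'_k}.
\]
A nontrivial element of $R_{Y_k}$ carries $P_k^-$ to $P_k^+$, so these sets are more than $6\Delta$ apart.

\medskip
\noindent{\bf Claim.} \emph{Let $x\in Z$ and $y\in gZ$. The nearest point of $Y_k$ to $x$ lies in $P_k^-$, unless $k=1$ and $x\in Y_1$. The nearest point of $Y_k$ to $y$ lies in $P_k^+$, unless $k=m$ and $y\in Y_m$. There are no exceptions when $x\in Z_i$ and $y\in gZ_i$.}

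\begin{proof}
The projection of the subtree $Z^Y$ to $Y$ is $P_Y$. This gives the case $k=1$. It also shows that $Y_{k+1}$ projects into $P_k^+$ on $Y_k$, and that $Y_k$ projects into $P_{k+1}^-$ on $Y_{k+1}$. If $x$ lies in $Y_k$ or projects into $P_k^-$, then every geodesic from $x$ to $Y_{k+1}$ meets $Y_k$. So $x$ has the same projection to $Y_{k+1}$ as some point of $Y_k$, and this lies in $P_{k+1}^-$. The statement about $y$ is symmetric.
\end{proof}

When neither exception occurs at $k$, the geodesic $[x,y]$ therefore runs in $Y_k$ from a point of $P_k^-$ to a point of $P_k^+$.

\subsection{The induction step}
Taking $x=o$ and $y=go$ gives conclusion (1) for $g$, and shows that $N'\to N_{i+1}$ is injective. Nontrivial elements of $N_i$ and of the $R_Y$ have no fixed points. Suppose that an element of $N'$ that is not conjugate into one of these factors has a fixed point. It then fixes a point of the invariant subtree $Z_{i+1}$, and after conjugation it fixes some $x\in Z$. It has a power $g$ with $m\geq3$, and the Claim with $k=2$ gives $gx\neq x$. This contradiction proves (b).

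For (c), let $Y\notin\cY_{i+1}$. Then $Y$ misses every $N_{i+1}$-translate of $Z_i$. Take $x,y\in Y\cap Z_{i+1}$. Among all pairs of translates of $Z$ that contain $x$ and $y$, choose one for which $m$ is least. After translating, $x\in Z$ and $y\in g_mZ$. If $m\geq1$, then minimality gives $x\notin Y_1$ and $y\notin Y_m$. So $[x,y]\subset Y$ shares a segment longer than $6\Delta$ with $Y_1$, which is impossible.

Hence $x,y\in Z$. Each of them lies in a member of $\cA$. This member meets $Z_i$, so it contains the point of $[x,y]$ nearest to $Z_i$. Both $x$ and $y$ are therefore within $\Delta$ of that point, which proves (c).

\subsection{Conclusion}
The tree $Z_{i+1}$ contains every edge that meets $Z_i$. So $\bigcup\cY_i=\cY$ and $\bigcup N_i=N$, and (1) follows. Moreover, $N$ is the free product of the $R_Y$ over a set that meets every $N$-orbit in $\cY$. Distinct nontrivial factors of a free product are not conjugate, and each is its own normalizer. So this set meets each orbit exactly once, and the stabilizer of $Y$ in $N$ is $R_Y$. Since $N$ acts freely, $H_1(\cT/N)$ is the abelianization of $N$, which is the direct sum of the groups $H_1(Y/R_Y)$. This proves (2). \qed

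\begin{remark}
By Theorem~\ref{thm:fp}, the question of Remark~\ref{rem:omega} is equivalent to the following one. Does every finitely generated group with word problem in $\NP$ embed in a group of type $\cP_\infty$ with word problem in $\NP$? Our estimate in Proposition~\ref{prop:U} raises the degree of the time bound at each level of the chain, and it would be interesting to know whether this loss is necessary.
\end{remark}

\begin{thebibliography}{99}

\bibitem{abdy} A.~Abrams, N.~Brady, P.~Dani and R.~Young, \emph{Homological and homotopical Dehn functions are different}, Proc. Natl. Acad. Sci. USA 110 (2013).

\bibitem{bbd} J.~Barnard, N.~Brady and P.~Dani, \emph{Super-exponential 2-dimensional Dehn functions}, Groups Geom. Dyn. 6 (2012); arXiv:0902.0082.

\bibitem{bm} L.~Bartholdi and R.~Mikhailov, \emph{Every countable group embeds in a group of type $\mathrm{FP}_n$}, arXiv:2609.37562.

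\bibitem{bdh} G.~Baumslag, E.~Dyer and A.~Heller, \emph{The topology of discrete groups}, J. Pure Appl. Algebra 16 (1980).

\bibitem{bb} M.~Bestvina and N.~Brady, \emph{Morse theory and finiteness properties of groups}, Invent. Math. 129 (1997).

\bibitem{be} R.~Bieri and B.~Eckmann, \emph{Finiteness properties of duality groups}, Comment. Math. Helv. 49 (1974).

\bibitem{bors} J.-C.~Birget, A.~Yu.~Ol$'$shanskii, E.~Rips and M.~V.~Sapir, \emph{Isoperimetric functions of groups and computational complexity of the word problem}, Ann. of Math. 156 (2002).

\bibitem{bbfs} N.~Brady, M.~R.~Bridson, M.~Forester and K.~Shankar, \emph{Snowflake groups, Perron--Frobenius eigenvalues and isoperimetric spectra}, Geom. Topol. 13 (2009).

\bibitem{bf} N.~Brady and M.~Forester, \emph{Density of isoperimetric spectra}, Geom. Topol. 14 (2010).

\bibitem{brown1} K.~S.~Brown, \emph{Cohomology of groups}, Graduate Texts in Mathematics 87, Springer, 1982.

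\bibitem{brown2} K.~S.~Brown, \emph{Finiteness properties of groups}, J. Pure Appl. Algebra 44 (1987).

\bibitem{bl} T.~Brown and I.~J.~Leary, \emph{Groups of type FP via graphical small cancellation}, preprint, 2020.

\bibitem{dgo} F.~Dahmani, V.~Guirardel and D.~Osin, \emph{Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces}, Mem. Amer. Math. Soc. 245 (2017).

\bibitem{fz} F.~Fournier-Facio and M.~C.~B.~Zaremsky, \emph{Finiteness properties and Higman's rope trick}, arXiv:2607.21727.

\bibitem{gj} P.~G.~Goerss and J.~F.~Jardine, \emph{Simplicial homotopy theory}, Birkh\"auser, 1999.

\bibitem{greechie} R.~J.~Greechie, \emph{Orthomodular lattices admitting no states}, J. Combin. Theory Ser. A 10 (1971).

\bibitem{gromov} M.~Gromov, \emph{Asymptotic invariants of infinite groups}, London Math. Soc. Lecture Note Ser. 182, Cambridge University Press, 1993.

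\bibitem{higman} G.~Higman, \emph{Subgroups of finitely presented groups}, Proc. Roy. Soc. Ser. A 262 (1961).

\bibitem{jr} R.~Ji and B.~Ramsey, \emph{The isocohomological property, higher Dehn functions, and relatively hyperbolic groups}, Adv. Math. 222 (2009).

\bibitem{leary1} I.~J.~Leary, \emph{Uncountably many groups of type FP}, Proc. Lond. Math. Soc. 117 (2018).

\bibitem{leary2} I.~J.~Leary, \emph{Subgroups of almost finitely presented groups}, Math. Ann. 372 (2018).

\bibitem{mihailova} K.~A.~Mihailova, \emph{The occurrence problem for direct products of groups}, Dokl. Akad. Nauk SSSR 119 (1958).

\bibitem{openai} OpenAI, \emph{A universal group of type $F_\infty$}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{papa} P.~Papasoglu, \emph{Isodiametric and isoperimetric inequalities for complexes and groups}, J. London Math. Soc. 62 (2000).

\bibitem{rips} E.~Rips, \emph{Subgroups of small cancellation groups}, Bull. London Math. Soc. 14 (1982).

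\bibitem{sapir} M.~Sapir, \emph{A Higman embedding preserving asphericity}, J. Amer. Math. Soc. 27 (2014); arXiv:1103.3873.

\bibitem{sw} R.~Sauer and J.~Weis, \emph{Polynomial homological Dehn functions from non-proper actions}, arXiv:2606.25897.

\bibitem{young} R.~Young, \emph{Homological and homotopical higher-order filling functions}, Groups Geom. Dyn. 5 (2011).

\end{thebibliography}

\end{document}
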